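\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\tflow}{T_{\rm maxflow}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calA}{\mathcal A}
\newcommand{\calF}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\polylog}{polylog}
\def\myparagraph#1{\vspace{4pt}\noindent{\bf #1~~}}

\title{\Large\bf Balanced Edge and Vertex Separators from\\ Polylogarithmically Many Maximum Flows}
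\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized $O(\sqrt{\log n})$ pseudo-approximation algorithm for the minimum balanced element cut problem, which generalizes balanced vertex and edge separators. On a graph with $n$ vertices and $m$ edges it uses $\polylog(n)$ maximum flow computations and $\Ot(m)+n^{1+o(1)}$ further time, so it runs in $m^{1+o(1)}$ time. For edge separators, and for sparsest cut, we obtain the same ratio in $O(m\polylog(n))$ time. The previous algorithms, due to Sherman for edges and to Kolmogorov and Spalding-Jamieson for elements, use about $n^\varepsilon$ maximum flows to reach the ratio $O(\sqrt{(\log n)/\varepsilon})$. Our results remove this tradeoff.

Both algorithms use a random walk that carries a vector of $O(\log n)$ signs and follows a flow determined by those signs. Each walk thus has its own direction, although only a few flows are computed in the graph.
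\end{abstract}

\section{Introduction}

Divide-and-conquer algorithms on graphs begin by deleting a cheap set of vertices or edges that splits the graph evenly. Following Kolmogorov and Spalding-Jamieson~\cite{KS}, we allow both kinds of deletion. Let $G=(V,E)$ have $n$ vertices and $m=\Omega(n)$ edges. Every vertex and edge has a weight $w(\cdot)$, which is either $\infty$ or a polynomially bounded nonnegative integer. An \textbf{element cut} is a partition $V=A\sqcup B\sqcup C$, and its cost is $w(C)+w(E(A,B))$. It is \textbf{$c$-balanced} if $|A|,|B|\le(1-c)n$. Infinite edge weights give vertex separators, and infinite vertex weights give edge separators. Let $\OPT_c$ be the least cost of a $c$-balanced element cut, which we assume is finite. A \emph{pseudo-approximation} is compared with $\OPT_c$, but its balance may be a smaller positive constant depending on $c$.

As a function of $n$, the best ratio known in polynomial time is $O(\sqrt{\log n})$~\cite{ARV,FHL,ACMM}. Let $\tflow=\Omega(m)$ be the time needed for a maximum flow in a directed network of size $O(m)$ with polynomially bounded integer capacities. The main theorem of~\cite{KS} gives the ratio $O(\sqrt{(\log n)/\varepsilon})$ in time $O(n^\varepsilon\,\tflow\polylog(n))$. It extends to element cuts a tradeoff that Sherman~\cite{Sherman} proved for edges in 2009. In this tradeoff the ratio $O(\sqrt{\log n})$ costs polynomially many flows, while polylogarithmically many flows give only $O(\log n)$. We obtain the better ratio with the smaller number of flows.

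\begin{theorem}\label{thm:main}
For every constant $c\in(0,1/2)$ there is a Monte-Carlo algorithm that, with high probability, finds a $\Theta(1)$-balanced element cut of cost $O(\OPT_c\cdot\sqrt{\log n})$ in time
\[
O(\tflow\cdot\polylog(n))+n^{1+o(1)}.
\]
\end{theorem}

Since $\tflow=m^{1+o(1)}$~\cite{CKL}, the running time is $m^{1+o(1)}$. For edges, a simpler algorithm runs in near-linear time. Write $\partial Z$ for the set of edges leaving $Z\subseteq V$.

\begin{theorem}\label{thm:edge}
There are Monte-Carlo algorithms that run in $O(m\polylog(n))$ time and find, with high probability,
\begin{itemize}
\item[(a)] a $\Theta(1)$-balanced edge separator of cost $O(\OPT_c\cdot\sqrt{\log n})$, for any constant $c\in(0,1/2)$;
\item[(b)] an $O(\sqrt{\log n})$-approximation to the sparsest cut, the minimizer of $w(\partial Z)/\min\{|Z|,n-|Z|\}$.
\end{itemize}
\end{theorem}

We leave two questions open. The first is whether the additive term in Theorem~\ref{thm:main} can be made near-linear. That term matters only when $m=n^{1+o(1)}$. The second concerns a separate result of~\cite{KS}, the ratio $O(\sqrt\beta/\varepsilon)$ for graphs with padding bound $\beta$. We do not remove its dependence on $\varepsilon$.

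\subsection{History}

\begin{table}[ht]
\centering\footnotesize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Ratio}&\textbf{Running time}&\textbf{Cut}&\textbf{Ref}\\
\hline
$O(\log n)$&polynomial&edge, vertex&\cite{LR}\\
$O(\sqrt{\log n})$&polynomial&edge, vertex&\cite{ARV,FHL,ACMM}\\
$O(\sqrt{\log n})$&$\Ot(n^2)$&edge&\cite{AHK}\\
$O(\log n)$&$\Ot(1)$ flows&edge&\cite{AK,OSVV}\\
$O(\sqrt{(\log n)/\varepsilon})$&$\Ot(n^\varepsilon)$ flows&edge&\cite{Sherman,Kol}\\
$O(\sqrt{(\log n)/\varepsilon})$&$\Ot(n^\varepsilon)$ flows&element&\cite{KS}\\
$O(\log n/\log\log n)$&$\Ot(1)$ flows&edge (sparsest cut)&\cite{SJ}\\
\hline
$O(\sqrt{\log n})$&$\Ot(1)$ flows and $n^{1+o(1)}$&element&Theorem~\ref{thm:main}\\
$O(\sqrt{\log n})$&$\Ot(m)$&edge&Theorem~\ref{thm:edge}\\
\hline
\end{tabular}
\caption{Algorithms for balanced separators and sparsest cut. Factors $\polylog(n)$ are hidden by $\Ot$.}
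\end{table}

Leighton and Rao~\cite{LR} obtained the ratio $O(\log n)$ by linear programming. Arora, Rao and Vazirani~\cite{ARV} reached $O(\sqrt{\log n})$ by semidefinite programming, and their result was extended to vertex separators in~\cite{FHL,ACMM}. A recent preprint~\cite{OAI} reports that their relaxation has an integrality gap matching this ratio up to a power of $\log\log n$.

The use of a few single-commodity flows goes back to the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV}, whose ratio $O(\log^2n)$ was improved to $O(\log n)$ in~\cite{AK,OSVV}. Sherman~\cite{Sherman} showed that the spectral certificate of this game cannot give a ratio better than $\Omega(\log n/\log\log n)$. Spalding-Jamieson~\cite{SJ} recently matched that bound. Sherman obtained his tradeoff by chaining flows in correlated Gaussian directions. Kolmogorov~\cite{Kol} and Lau, Tung and Wang~\cite{LTW} simplified the method by searching for paths that violate the triangle inequality, and the latter extended it to directed and vertex expansion. The algorithm of~\cite{KS} uses the same chaining.

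\subsection{Technical Overview}

Like earlier work, we use the Matrix Multiplicative Weights Update (MMWU) method of Arora and Kale~\cite{AK}. In each round the vertices receive vectors $v_x\in\RR^d$ with $d=\Theta(\log n)$. Roughly, an oracle must find a cheap balanced cut or connect many pairs of far apart vertices. If there is no cheap cut, one flow computation moves many vertices a constant distance in the projection on a random direction. Chaining $R$ such flows moves them by $\Omega(R)$ in projection, and $R\approx\sqrt d$ forces a constant Euclidean distance. All vertices share the same directions, however, and only an $e^{-O(R^2)}$ fraction is guaranteed to complete a chain. This is where the factor $n^\varepsilon$ comes from.

\myparagraph{Technical contribution \#1: a walk with its own direction}
Suppose that we can query a flow $f^u$ for every $u\in\{\pm1\}^d$. A particle with sign vector $u$ follows $f^u$, and at a sink it flips a coordinate of $u$ and continues. No particle is lost, and a short calculation shows that a typical particle travels a constant distance (Section~\ref{sec:walk}). The flipping rule is modeled on the zig-zag sampler~\cite{BFR}.

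With edge capacities we take $f^u=d^{-1/2}\sum_iu_if_i$ for $d$ feasible flows $f_1,\dots,f_d$. Their contributions to an edge partly cancel, so $f^u$ is feasible on average. This cancellation gives the ratio $\sqrt d$ in place of $d$. To simulate the walks quickly, we either cap the edge weights or gather the vertices at fewer hubs (Section~\ref{sec:edge}).

\myparagraph{Technical contribution \#2: learning the flows at a sparse scale}
Flows that cross a vertex through different edges do not cancel, so for vertex capacities we let $f^u$ depend nonlinearly on $u$. We find a scale at which, after clustering, each cluster has only $n^{o(1)}$ clusters nearby. Very short chains suffice to reach this scale. On the cluster graph, smoothed flows are well approximated by polynomials in $u$ of degree $o(\log n)$. We learn these polynomials and run the walk on them, with no further flow computations in $G$ (Section~\ref{sec:element}).

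\myparagraph{Bit complexity}
As in~\cite{KS}, no capacity in our networks involves the coordinates of the vectors $v_x$. All capacities become polynomially bounded integers after scaling. The geometric steps are stated with real arithmetic and exact Gaussian samples.

\section{Preliminaries}

Hidden constants may depend on $c$, and $n$ is assumed to exceed a large constant. Logarithms are natural, and ``w.h.p.'' means with probability $1-n^{-\Omega(1)}$.

For $Z\subseteq V$, let $\capa(Z)$ be the least cost of an element cut $(A,B,C)$ with $A\subseteq Z$ and $B\subseteq V\setminus Z$. For edge separators, $\capa(Z)=w(\partial Z)$. Take an optimal $c$-balanced cut and distribute $C$ so that the two sides are as equal as possible. This gives a set $Z$ with
\begin{equation}\label{eq:Z}
cn\le|Z|\le(1-c)n,\qquad\capa(Z)\le\OPT_c.
\end{equation}

Let $D$ be a nonnegatively weighted graph on $V$. We write $\calL(D)$ for its Laplacian and $D(Z)$ for the weight of its edges leaving $Z$. Degrees in $D$ are weighted. Given vectors $v_x\in\RR^d$ and a set $S\subseteq V$ whose vectors have mean $\bar v_S$, put
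\[
\calE(D)=\sum_{\{x,y\}}D_{xy}\|v_x-v_y\|^2,\qquad
\var(S)=\sum_{x\in S}\|v_x-\bar v_S\|^2=\frac1{|S|}\sum_{\{x,y\}\subseteq S}\|v_x-v_y\|^2 .
\]
We call $(v_x)_{x\in S}$ \textbf{well spread} if $|S|\ge n/2$, all norms are at most $1$, and $\var(S)\ge\xi n$ for a fixed constant $\xi>0$.

\begin{lemma}[{\cite{ARV}; see~\cite[Section 5]{KS}}]\label{lem:gap}
There are constants $c',\sigma,\zeta>0$, depending only on $\xi$, such that the following holds for well-spread vectors, with $k=\lceil c'n\rceil\le n/4$. For $g\in\RR^d$, let $A_g$ and $B_g$ be the first and last $k$ points of $S$ in the order of $\ip g{v_x}$, and let
\[
\gap(g)=\min_{x\in A_g,\,y\in B_g}\ip g{v_y-v_x}\ge0.
\]
Then $\Pr[\gap(g)\ge\sigma]\ge\zeta$ for $g\sim\calN(0,I_d)$.
\end{lemma}

Throughout, $\Phi$ denotes a $d\times d$ matrix with independent $\calN(0,1/d)$ entries. We use the standard bound $\Pr[\|\Phi\|>3]\le e^{-d/2}$.

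\section{The matrix multiplicative weights method}

We reduce both theorems to the following task, a variant of the oracles in~\cite{AK,Kol,KS}.

\medskip\noindent
\fbox{\parbox{0.97\textwidth}{
\textbf{Input}: a power of two $\alpha\in[1/n,{\rm poly}(n)]$, and well-spread vectors $(v_x)_{x\in S}$ of dimension $d=\Theta(\log n)$.

\textbf{Output}: except with failure probability $\log^{-4}n$, one of the following.

(i) A $\Theta(1)$-balanced element cut of cost $O(\alpha\sqrt{\log n})$.

(ii) A \emph{feedback pair}: weighted graphs $D,F$ on $S$, with $\Ot(m)$ edges and degrees at most $(\alpha\log n)/n$, such that $\calE(D)-2\calE(F)\ge\alpha$.

\textbf{Soundness}: every fixed $Z\subseteq V$ satisfies $\E\,(D(Z)-F(Z))_+\le\capa(Z)$, where we set $D=F=0$ if no feedback pair is returned.
}}
\medskip

\begin{theorem}\label{thm:oracle}
This oracle can be implemented
\begin{itemize}
\item[(a)] for edge separators, in $\Ot(m)$ time;
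\item[(b)] for element cuts, with $\log^{1+o(1)}n$ maximum flows and $\Ot(m)+n^{1+o(1)}$ further time.
\end{itemize}
\end{theorem}

Before proving Theorem~\ref{thm:oracle}, we deduce the main results from it, using two known facts.

\begin{theorem}[{\cite[Corollary 3.2 and Lemma 7.2]{AK}}]\label{thm:AK}
Let $N_1,\dots,N_T$ be symmetric $n\times n$ matrices of norm at most $\rho$, and let $0<\eta\le1/\rho$. Let $X_t$ be the matrix $\exp(-\eta\sum_{j<t}N_j)$, scaled to have trace $n$.
\begin{itemize}
\item[(a)] The average $\bar N$ of the $N_t$ satisfies $\lambda_{\min}(\bar N)\ge\frac1{Tn}\sum_tN_t\bullet X_t-\eta\rho^2-\frac{\log n}{\eta T}$.
\item[(b)] Suppose that $T\le\polylog(n)$ and each $N_j$ has $\Ot(m)$ nonzero entries. Let $v^*_x$ be Gram vectors of $X_t$. In $\Ot(m)$ time one can compute vectors $v_x$ of dimension $\Theta(\log n)$ with $\sum_x\|v_x\|^2=n$ such that, w.h.p., for all $x,y$,
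\[
\bigl|\|v_x^*-v_y^*\|^2-\|v_x-v_y\|^2\bigr|\le\tfrac14\|v_x-v_y\|^2+\tfrac1n .
\]
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:edge}(a)]
Fix $\alpha$. Put $K=32/c$, $\rho=2\log n$, $\eta=1/(8\rho^2)$ and $T=\lceil64\rho^2\log n\rceil$. In round $t$ we compute the vectors of Theorem~\ref{thm:AK}(b) and the set $S=\{x:\|v_x\|^2\le K\}$, which omits at most $n/K$ vertices. Let $\Pi_S$ be the orthogonal projection onto the vectors that are supported on $S$ and sum to zero.
\begin{itemize}
\item If $\var(S)\le n/4$, set $N_t=I-\Pi_S$. Then $N_t\bullet X_t\ge n-\frac54\var(S)-1\ge n/2$.
\item Otherwise, call the oracle on the well-spread vectors $v_x/\sqrt K$. Stop if it fails or returns a cut. If it returns a feedback pair, set $N_t=\frac n\alpha(\calL(D)-\calL(F))$. The inequality in (ii) also holds for the unscaled vectors, so $N_t\bullet X_t\ge\frac n\alpha(\frac34\calE(D)-\frac54\calE(F))-\log n\ge n/2$.
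\end{itemize}
In both cases $\|N_t\|\le\rho$. Since $T=O(\log^3n)$, the probability that some subroutine fails is $o(1)$. If none fails and all $T$ rounds are completed, then $\lambda_{\min}(\bar N)\ge1/4$.

Suppose that $\alpha\ge K\cdot\OPT_c$. Take $Z$ from~\eqref{eq:Z} and let $\chi=\mathbf 1_Z-\frac{|Z|}n\mathbf 1$. The entries of $\chi$ lie in $[-1,1]$ and sum to zero, and $\|\chi\|^2\ge cn/2$. In a round of the first kind,
\[
\chi^TN_t\chi=\sum_{x\notin S}\chi_x^2+\frac1{|S|}\Bigl(\sum_{x\notin S}\chi_x\Bigr)^2\le\frac{2n}K .
\]
In a round of the second kind, $\chi^TN_t\chi=\frac n\alpha(D(Z)-F(Z))$. By soundness, its positive part has conditional expectation at most $n/K$. Setting $N_t=0$ once the run has stopped, we get $\E(\chi^T\bar N\chi)_+\le2n/K=cn/16$. On the other hand, $\lambda_{\min}(\bar N)\ge1/4$ forces $\chi^T\bar N\chi\ge cn/8$. By Markov's inequality, the run returns a cut with probability at least $1/2-o(1)$.

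We make $O(\log n)$ runs for each of the $O(\log n)$ values of $\alpha$ and return the cheapest cut found. W.h.p.\ its cost is $O(\max\{\OPT_c,1/n\}\sqrt{\log n})$. If $\OPT_c=0$, this integer is less than $1$ and so is zero. The running times follow from Theorem~\ref{thm:oracle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}(b)]
We treat concentrated vectors with one extra flow, as Arora and Kale do (see~\cite[Section 3]{Sherman}). Let $Z$ be optimal, with $|Z|\le n/2$ and $w(\partial Z)=\phi|Z|$. We may assume $\phi>0$. Run the algorithm above with $S=\{x:\|v_x\|^2\le4\}$, so that $|S|\ge3n/4$, and with the following rules.

If $\var(V)\le n/4$, set $N_t=I-\Pi_V$, for which $\chi^TN_t\chi=0$. Otherwise, if $\var(S)\ge n/100$, call the oracle on the vectors $v_x/2$. In the remaining case $\sum_{x\notin S}\|v_x-\bar v_S\|^2\ge0.24n$. Let each $x\notin S$ supply $\mu=10\alpha/n$ units, to be absorbed evenly by $S$. Theorem~\ref{thm:peng} below gives either a cut of sparsity at most $2\mu$, which we return, or a feasible flow meeting these demands. The endpoints of its paths form a graph $D$ with degrees at most $\mu$ and $D(Z)\le w(\partial Z)$. From $\|v_x-v_y\|^2\ge\frac12\|v_x-\bar v_S\|^2-\|v_y-\bar v_S\|^2$ we get $\calE(D)\ge0.11\mu n\ge\alpha$. So $(D,0)$ can be used as a feedback pair on $V$.

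If $\alpha\ge16\phi n$, then $\E(\chi^T\bar N\chi)_+\le|Z|/16$, whereas $\lambda_{\min}(\bar N)\ge1/4$ forces $\chi^T\bar N\chi\ge|Z|/8$. With probability at least $1/2-o(1)$ the run therefore returns a cut of sparsity $O(\alpha\sqrt{\log n}/n)$. We repeat over all $\alpha$ as before.
\end{proof}

\section{Maximum flow subroutines}

With dynamic trees one can, in $\Ot(m)$ time, make a flow acyclic and list the endpoints and values of a decomposition into $O(m)$ paths~\cite{ST,Sherman}. We do this for every flow returned by a flow algorithm. For element cuts we use the following form of the construction in~\cite[Section 5]{KS}.

\begin{lemma}\label{lem:flow}
Let $A,B\subseteq V$ be disjoint sets of size $k$, and let $\mu>0$. One maximum flow and $\Ot(m)$ further time give either a $\frac k{2n}$-balanced element cut of cost at most $\mu k/2$, or a bipartite graph $D$ between $A$ and $B$ with the following properties. It has $O(m)$ edges, degrees at most $\mu$ and total weight at least $\mu k/2$, and $D(Z)\le\capa(Z)$ for all $Z$.
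\end{lemma}
\begin{proof}
Split each vertex and edge in the usual way, so that its weight is its capacity. Join a source to $A$, and $B$ to a sink, by arcs of capacity $\mu$. Flow paths consume capacity at their endpoints too. A minimum cut yields an element cut $(X,Y,U)$ whose cost plus $\mu|A\cap Y|+\mu|B\cap X|$ is at most the flow value. If that value is at most $\mu k/2$, then each of $X$ and $Y$ omits at least $k/2$ vertices. Otherwise let $D$ record the endpoints of the flow paths. Every path from $Z$ to $V\setminus Z$ meets a deleted element of the cut defining $\capa(Z)$, so $D(Z)\le\capa(Z)$.
\end{proof}

For edge separators, approximate flows suffice.

\begin{theorem}[Peng~\cite{Peng}]\label{thm:peng}
Fix a constant $\epsilon>0$. Take a connected undirected graph with polynomially bounded capacities $w$, and demands $b$ that sum to zero. In $\Ot(m)$ time one can find w.h.p.\ a flow meeting $b$ and a set $Y$ such that the congestion of the flow is at most $(1+\epsilon)|b(Y)|/w(\partial Y)$. In particular, one can find a feasible $s$-$t$ flow and an $s$-$t$ cut whose values are within a factor $1+\epsilon$.
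\end{theorem}

\section{A random walk steered by signs}\label{sec:walk}

Let $Q=\{\pm1\}^d$, and let $\E_u$ denote the uniform average over $Q$. Let $\Gamma$ be an undirected graph with a point $z_x\in\RR^d$ at each node $x$.

\begin{definition}
A \emph{steered flow} on $\Gamma$ specifies, for each $u\in Q$, an antisymmetric function $f^u(x,y)$ on adjacent pairs, vectors $a_x(u)\in\RR^d$, and numbers $s_x(u)\ge\|a_x(u)\|$. The $i$th coordinate $a_{x,i}(u)$ must not depend on $u_i$, and the net inflow at each node must be
\begin{equation}\label{eq:cons}
\sum_yf^u(y,x)=\ip u{a_x(u)}.
\end{equation}
Its \emph{loads}, \emph{mass} and \emph{gain} are
\[
\ell(xy)=\E_u|f^u(x,y)|,\qquad\Sigma=\sum_x\E_us_x(u),\qquad\gain=\sum_x\ip{\E_ua_x(u)}{z_x}.
\]
\end{definition}

Assume $\Sigma>0$. The \emph{walk} starts in the state $(x,u)$ with probability $2^{-d}s_x(u)/\Sigma$. In a state $(x,u)$ it takes one of the following options, with probability proportional to its weight:
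\begin{itemize}
\item \emph{move} to $(y,u)$, with weight $(f^u(x,y))_+$;
\item \emph{flip} the sign $u_i$, with weight $(u_ia_{x,i}(u))_+$;
\item \emph{stop}, with weight $s_x(u)/\sqrt d$.
\end{itemize}
Let $t(x,u)$ be the sum of these weights. Let $(X,U)$ and $(X',U')$ be the first and last states.

\begin{lemma}\label{lem:walk}
(a) The walk stops almost surely, and $(X',U')$ has the same law as $(X,U)$.\\
(b) The expected number of visits to $(x,u)$ is at most $2^{-d}\sqrt d\,t(x,u)/\Sigma$. In expectation there are at most $\sqrt d\,\ell(xy)/\Sigma$ moves along an edge $xy$, and at most $d$ flips.\\
(c) $\E\|z_{X'}-z_X\|\ge\gain/(3\Sigma)$.
\end{lemma}
\begin{proof}
\myparagraph{(a), (b)}
Regard moves and flips as weighted arcs between states. Add a root, joined to and from each state $(x,u)$ by arcs of weight $s_x(u)/\sqrt d$. Because $a_{x,i}$ does not depend on $u_i$, the weight leaving $(x,u)$ minus the weight entering it is
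\[
\sum_yf^u(x,y)+\sum_i\bigl[(u_ia_{x,i}(u))_+-(-u_ia_{x,i}(u))_+\bigr].
\]
This is zero by~\eqref{eq:cons}, so the weighted digraph is Eulerian. Hence the component of the root is strongly connected, and the stationary random walk on it uses each arc with frequency proportional to its weight. Our walk is one excursion from the root, whose out-degree is $2^d\Sigma/\sqrt d$. So the expected number of traversals of an arc in this component is exactly $2^{-d}\sqrt d/\Sigma$ times its weight. Arcs outside the component are never used. Every stop or flip of positive weight lies in the component, since it has $s_x(u)>0$. This proves (a) and (b), where for flips we use $\sum_i|a_{x,i}(u)|\le\sqrt d\,s_x(u)$.

\myparagraph{(c)}
Put $\lambda=\E\|z_{X'}-z_X\|$. By (a), $\E\ip{U'}{z_{X'}}=\E\ip U{z_X}$. Since $\|U'\|=\sqrt d$,
\[
\sqrt d\,\lambda\ge\E\ip{U'}{z_{X'}-z_X}=\E\ip{U-U'}{z_X}
=\E\sum_{\rm flips}2u_iz_{x,i}-\E\sum_{\rm flips}2u_i(z_x-z_X)_i .
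\]
In each term of these sums, $(x,u)$ is the state before the flip and $i$ is the flipped coordinate.

Averaging over $u_i$ first gives $\E_u[2u_i(u_ia_{x,i}(u))_+]=\E_ua_{x,i}(u)$. By the exact count of traversals, the first sum has expectation $\sqrt d\,\gain/\Sigma$.

For the second sum, condition on the walk up to a visit to $(x,u)$. By Cauchy--Schwarz, the next step contributes in expectation at most
\[
\frac{2\|a_x(u)\|}{t(x,u)}\,\|z_x-z_X\|\le2\sqrt d\cdot\Pr[\text{the walk stops at this visit}]\cdot\|z_x-z_X\|.
\]
Summing over all visits and taking expectations gives at most $2\sqrt d\,\lambda$. Hence $3\lambda\ge\gain/\Sigma$.
\end{proof}

\section{First approach: signed sums of flows}\label{sec:edge}

In this section all vertex weights are infinite. We use a small constant $\epsilon\le c'/4$ and a power of two $\mu=\Theta(\alpha\sqrt d/n)$, both fixed in Section~\ref{sec:edgewrap}. Sample $\Phi$ and write its rows as $g_i/\sqrt d$. By Lemma~\ref{lem:gap} and a Chernoff bound, w.h.p.
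\begin{equation}\label{eq:goodPhi}
\|\Phi\|\le3,\qquad\sum_{i=1}^d\gap(g_i)\ge\zeta\sigma d/2 .
\end{equation}

\subsection{Capping the weights}

The expected length of a walk grows with the total edge weight. We therefore arrange that heavy edges are used only when few walks are needed.

\begin{definition}
A \emph{hub system} is a nonempty set $H\subseteq V$ with numbers $J_{xh}\ge0$ for $x\in V$ and $h\in H$, of which $O(m)$ are nonzero. We require that $\sum_hJ_{xh}\le\mu$ for all $x$, and that $\sum_{x,h}J_{xh}\ge(1-\epsilon)\mu n$. In addition, for every $Z$, the pairs $(x,h)$ separated by $Z$ must have total $J$-value at most $w(\partial Z)$.
\end{definition}

\begin{lemma}\label{lem:hubs}
In $\Ot(m)$ time one can find w.h.p.\ either a $\Theta(1)$-balanced edge separator of cost at most $2\mu n$, or a hub system $(H,J)$ and flows $f_1,\dots,f_d$ with the following properties. The flow $f_i$ sends at least $\mu k/4$ units from $A_{g_i}$ to $B_{g_i}$, each vertex supplies or absorbs at most $\mu$ units, and $|f_i(e)|\le\min\{w(e),\mu n/|H|\}$ for every edge $e$.
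\end{lemma}
\begin{proof}
Start with $H=V$ and $J_{xx}=\mu$, and repeat the following step. Call an edge \emph{heavy} if its weight exceeds $\omega=\mu n/|H|$, and cap such weights at $\omega$. For each $i$, attach a source to $A_{g_i}$ and a sink to $B_{g_i}$ by edges of capacity $\mu$, and compute a flow and a cut within a factor $2$. If all $d$ flows have value at least $\mu k/4$, we are done.

Otherwise some cut has value at most $\mu k/2$. It gives a set $Y$ with $k/2\le|Y|\le n-k/2$ whose boundary has capped weight at most $\mu k/2$. Let $H'$ consist of the endpoints of the heavy edges in $\partial Y$. Then $|H'|\le\mu k/\omega\le|H|/4$. If $H'$ is empty, return $Y$.

If $H'$ is nonempty, go back to the original weights, replacing $\infty$ by $2\mu n$. Attach a source to every vertex by an edge of capacity $\mu$, treat $H'$ as the sink, and compute a flow and a cut within a factor $1+\epsilon/2$. If the flow has value at least $(1-\epsilon)\mu n$, its path decomposition is a hub system on $H'$, and we repeat the step with that system. This happens $O(\log n)$ times.

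If the flow is smaller, the sink side $Y'\supseteq H'$ of the cut satisfies $\mu|Y'|+w(\partial Y')\le(1-\epsilon/2)\mu n$. If $|Y'|\ge\epsilon n$, return $Y'$. Otherwise return $Y\cup Y'$, which leaves at least $k/4$ vertices on each side. The heavy edges of $\partial Y$ lie inside $Y'$, so this cut costs at most $\mu k/2+\mu n$.
\end{proof}

\subsection{The steered flow}

Suppose that Lemma~\ref{lem:hubs} returns a hub system and flows. Let $b_x\in\RR^d$ have as its $i$th coordinate the net inflow of $f_i$ at $x$, divided by $\sqrt d$. Then $\|b_x\|\le\mu$, and $b_x=0$ outside $S$. With $\gamma=c'\zeta\sigma/8$, \eqref{eq:goodPhi} gives
\begin{equation}\label{eq:gain0}
\sum_{x\in S}\ip{b_x}{\Phi v_x}\ge\frac1d\sum_i\frac{\mu k}4\gap(g_i)\ge\gamma\mu n .
\end{equation}

For each $h\in H$ with $s_{\hat h}:=\sum_{x\in S}J_{xh}>0$, add to $G$ a new node $\hat h$, adjacent to the vertices $x\in S$ with $J_{xh}>0$. Call the resulting graph $\Gamma$. Let $p_{\hat h}$ be the distribution $J_{xh}/s_{\hat h}$ on $S$, and let $v_{\hat h}$ be the mean of $v_x$ under it. For $x\in S$, let $p_x$ be the point mass at $x$. For $e\in E$ and $x\in S$ define
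\[
f^u(e)=\frac1{\sqrt d}\sum_iu_if_i(e),\qquad f^u(x,\hat h)=\frac{J_{xh}}\mu\ip u{b_x},
\]
\[
s_x=\mu-\sum_hJ_{xh},\qquad a_x=\frac{s_x}\mu\,b_x,\qquad a_{\hat h}=\sum_{x\in S}\frac{J_{xh}}\mu\,b_x .
\]
Put $z=\Phi v$ on $S$ and on the new nodes, and let $z,a,s$ vanish on $V\setminus S$. Then~\eqref{eq:cons} holds and $\|a\|\le s$ at every node, so this is a steered flow. Its mass is $\Sigma=\mu|S|$. Since the signs $u_i$ are orthonormal,
\begin{equation}\label{eq:cancel}
\ell(e)\le\Bigl(\frac1d\sum_if_i(e)^2\Bigr)^{1/2}\le w(e),\qquad\ell(x\hat h)\le J_{xh}.
\end{equation}

\begin{lemma}\label{lem:pair}
Run the walk, and then draw $y\sim p_X$ and $y'\sim p_{X'}$ independently.\\
(a) $\E\|v_y-v_{y'}\|^2\ge\gamma^2/144$.\\
(b) Any fixed $Z\subseteq V$ separates $y$ from $y'$ with probability at most $8\sqrt d\,w(\partial Z)/(\mu n)$.\\
(c) After $\Ot(m)$ preprocessing, a walk can be simulated in expected time $\Ot(m/|H|)$.
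\end{lemma}
\begin{proof}
\myparagraph{(a)}
Let $\nu^2=\Sigma^{-1}\sum_{x\in S,h}J_{xh}\|v_x-v_{\hat h}\|^2$. By~\eqref{eq:gain0} and Cauchy--Schwarz,
\[
\gain\ge\gamma\mu n-3\sum_{x\in S,h}J_{xh}\|v_x-v_{\hat h}\|\ge(\gamma-3\nu)\Sigma.
\]
Lemma~\ref{lem:walk}(c) and $\|\Phi\|\le3$ give $\gamma\le9\,\E\|v_{X'}-v_X\|+3\nu$. By Lemma~\ref{lem:walk}(a),
\[
\E\|v_y-v_{y'}\|^2=\E\|v_{X'}-v_X\|^2+2\nu^2 .
\]
Hence $\gamma\le12(\E\|v_y-v_{y'}\|^2)^{1/2}$.

\myparagraph{(b)}
Place each $\hat h$ on the same side as $h$. By~\eqref{eq:cancel} and the definition of a hub system, the edges of $\Gamma$ that cross have total load at most $2w(\partial Z)$. The walk therefore crosses at most $2\sqrt d\,w(\partial Z)/\Sigma$ times in expectation. Each of the pairs $(y,X)$ and $(y',X')$ equals $(x,\hat h)$ with probability $J_{xh}/\Sigma$, so it is separated with probability at most $w(\partial Z)/\Sigma$. Finally, $\Sigma\ge\mu n/2$.

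\myparagraph{(c)}
Each option has an upper bound on its weight that does not depend on $u$. These bounds are $\sqrt d\,\mu n/|H|$ for an edge of $G$, $\sqrt d\,J_{xh}$ for a new edge, $|a_{x,i}|$ for a flip, and $s_x/\sqrt d$ for a stop. Let $\bar t(x)$ be their sum at the node $x$. We propose options in proportion to the bounds and apply rejection sampling. A visit to $(x,u)$ takes $\bar t(x)/t(x,u)$ proposals in expectation, each in $\Ot(1)$ time. By Lemma~\ref{lem:walk}(b), the expected total is at most $\sqrt d\sum_x\bar t(x)/\Sigma=O(dm/|H|)$ proposals.
\end{proof}

\subsection{Wrap-up: proof of the first oracle bound}\label{sec:edgewrap}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}(a)]
A cut from Lemma~\ref{lem:hubs} is a valid output. Otherwise run $|H|\lceil\log^2n\rceil$ independent walks, and draw $\lceil n/|H|\rceil$ pairs $(y,y')$ from each. This gives $q=\Theta(n\log^2n)$ pairs. Call a new node \emph{large} if $s_{\hat h}\ge\epsilon\mu n/|H|$. Keep a pair only if its walk starts and stops at large nodes. Let $D$ give weight $300\alpha/(\gamma^2q)$ to each kept pair, and let $F=0$. We return $(D,F)$ if it satisfies (ii).

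\myparagraph{Energy}
The nodes that are not large have total $s$-value at most $2\epsilon\mu n$. A walk is therefore discarded with probability at most $8\epsilon$. Count a discarded pair as having squared distance $0$. Squared distances are at most $4$, so for a small enough constant $\epsilon$, Lemma~\ref{lem:pair}(a) leaves a mean of at least $\gamma^2/200$. By Hoeffding's inequality over the independent walks, the empirical mean is w.h.p.\ at least $\gamma^2/300$. This means that $\calE(D)\ge\alpha$.

\myparagraph{Degrees}
The expected number of walks that start at a large node $\hat h$ is $\Theta(|H|s_{\hat h}\log^2n/\Sigma)$, which is $\Omega(\log^2n)$. The same holds for the walks that stop there. W.h.p.\ all these counts are at most twice their expectations. Given this, a vertex $x$ appears in $O(\log^2n\sum_hJ_{xh}/\mu)=O(\log^2n)$ kept pairs in expectation. The draws are independent given the walks, so the bound $O(\log^2n)$ holds w.h.p.\ for all $x$. The degrees of $D$ are then $O(\alpha/n)$.

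\myparagraph{Soundness and time}
By Lemma~\ref{lem:pair}(b), $\E D(Z)\le w(\partial Z)$ once $\mu\ge2400\alpha\sqrt d/(\gamma^2n)$. We take the least such power of two. Withholding the output cannot increase this expectation. By Lemma~\ref{lem:pair}(c) the expected time is $\Ot(m)$, and we abort after $\log^5n$ times that bound. The failure probability is at most $\log^{-5}n+n^{-\Omega(1)}$.
\end{proof}

\section{Second approach: learning flows at a sparse scale}\label{sec:element}

We return to general element cuts. Put $\Delta=\theta/\sqrt d$, where $\theta>0$ is a small constant fixed in Section~\ref{sec:elwrap}. Let $\mu$ be the least power of two that is at least $4\alpha/(k\Delta)$.

\subsection{Choosing the scale}

We cluster the points by least rank in a random order, as in~\cite{Cohen,CKR}. Locality-sensitive hashing~\cite{DIIM} takes the place of exact balls.

\begin{lemma}\label{lem:scale}
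In $n^{1+o(1)}$ time one can compute w.h.p.\ an integer $R$ with $2\le R\le(\log\log n)^{o(1)}$, and the following objects for $r=\sqrt{R\Delta}$.
\begin{itemize}
\item A set $S'\subseteq S$ with $|S\setminus S'|=o(n)$, and a map $\ctr:S'\to S$ with $\|v_x-v_{\ctr(x)}\|\le r$.
\item The graph $\Gamma$ on the set of \emph{centers} $\ctr(S')$ that joins all pairs at distance at most $4r$. Each center has at most $\Lambda=n^{o(1)}$ neighbors.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L=\lfloor\sqrt{\log\log\log n}\rfloor$ and $r_j=L^j\sqrt\Delta$. Balls $B(x,\cdot)$ are Euclidean balls in $S$. For $1\le j\le L+2$, consider the hash $x\mapsto\lfloor\ip g{v_x}/r_j+t\rfloor$, with $g\sim\calN(0,I_d)$ and $t$ uniform in $[0,1]$. It separates two points at distance $s$ with probability $\E\min\{1,|\calN(0,1)|s/r_j\}$. This is at most $4/L$ if $s\le4r_{j-1}$, and at least $1/2$ if $s>r_j$. Concatenating $\lceil4\log_2n\rceil$ independent hashes gives a partition of $S$. Let $\calF_j$ consist of $n^{O(1/L)}\log n=n^{o(1)}$ independent such partitions. W.h.p.\ all their parts have diameter at most $r_j$, and every pair at distance at most $4r_{j-1}$ shares a part. The union $C_j(x)$ of the parts containing $x$ then satisfies
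\[
B(x,4r_{j-1})\subseteq C_j(x)\subseteq B(x,r_j).
\]

Rank the points $1,\dots,|S|$ uniformly at random, and let $\rk_j(x)$ be the least rank in $C_j(x)$. These values are found by taking the minimum in each part, and they are nonincreasing in $j$. Hence $\sum_{j=1}^L\log(\rk_j(x)/\rk_{j+2}(x))\le2\log n$ for each $x$. By averaging, there is a $j\le L$ for which
\[
S'=\{x\in S:\rk_j(x)\le\lambda\rk_{j+2}(x)\},\qquad\lambda=n^{1/\sqrt L},
\]
omits at most $2n/\sqrt L$ points. Fix this $j$. Put $R=L^{2j}$, so that $r=r_j$ and $R\le L^{2L}=(\log\log n)^{o(1)}$. For $x\in S'$, let $\ctr(x)$ be the point of rank $\rk_j(x)$.

Consider a ball $B=B(p,r_{j+1})$ with $p\in S$, and a center $\ctr(x)\in B$. Then $B\subseteq B(x,3r_{j+1})\subseteq C_{j+2}(x)$. So the rank of $\ctr(x)$ is at most $\lambda$ times the least rank in $B$. For any fixed set $B$, except with probability $n^{-3}$, the least rank in $B$ is $O(|S|\log n/|B|)$, and only $O(\lambda\log n)$ points of $B$ have rank within $\lambda$ times that bound. A union bound over $p$ and $j$ shows that each of these balls contains at most $\Lambda=O(\lambda\log n)$ centers. This bounds the number of neighbors in $\Gamma$, and also the number of centers in each part of $\calF_{j+1}$. We list the edges of $\Gamma$ by testing all pairs of centers in those parts.
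\end{proof}

From now on this clustering is fixed. For a center $p$, let $\pi_p=|\ctr^{-1}(p)|$.

\subsection{Short chains}

We extract matchings from flows as in~\cite{Kol,KS}. The procedure ${\tt Matching}(g)$ applies Lemma~\ref{lem:flow} to $A_g$ and $B_g$. If it obtains a cut, or a graph $D$ with $\calE(D)\ge\alpha$, it \emph{terminates the oracle} with that cut or with $(D,0)$. Both outputs are valid, because $\mu=O(\alpha\sqrt{\log n}/n)$.

Otherwise the edges of $D$ of squared length above $\Delta$ weigh at most $\alpha/\Delta\le\mu k/4$. The remaining edges weigh at least $\mu k/4$, so a maximal matching among them has at least $k/8$ pairs. Orient it from $A_g$ to $B_g$, drop the pairs not contained in $S'$, and call the result $M(g)$. We put $M(g)=\varnothing$ if the call terminates the oracle or if $\gap(g)<\sigma$. Thus
\begin{equation}\label{eq:pairs}
\ip g{v_y-v_x}\ge\sigma,\qquad\|v_y-v_x\|^2\le\Delta\qquad\text{for all }(x,y)\in M(g).
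\end{equation}
We run the procedure on whichever of $\pm g$ has positive first coordinate, so that $M(-g)$ can be defined as the reversal of $M(g)$. We regard $M$ as a deterministic function.\footnote{If the flow algorithm is randomized, fix its random string for the whole oracle call. Check each answer and put $M(g)=\varnothing$ when it is wrong. W.h.p.\ this affects a set of directions of measure $o(1)$.} If a Gaussian direction terminates the oracle with probability less than $\zeta/2$, then Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:large}
\E|M(g)|\ge\delta n,\qquad\text{where }\delta=c'\zeta/20 .
\end{equation}

Let $g_1,\dots,g_R$ be the stationary Markov chain of standard Gaussian vectors in which consecutive vectors have correlation $1-1/R$. A \emph{chain} is a sequence $(x_0,\dots,x_R)$ with $(x_{t-1},x_t)\in M(g_t)$ for all $t$. Distinct chains differ in every position. Put
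\[
\kappa=\tfrac14\delta^{2R^2}=(\log n)^{-o(1)}.
\]
The next estimate is a form of the chaining bounds of Sherman~\cite{Sherman} and Kolmogorov~\cite{Kol}, which also rest on reverse hypercontractivity. We include a proof of the form we need.

\begin{lemma}\label{lem:chains}
If~\eqref{eq:large} holds, the expected number of chains is at least $4\kappa n$.
\end{lemma}
\begin{proof}
Let $P$ be the transition operator of the Gaussian chain. Borell's inequality~\cite{Borell} states that $\|P\psi\|_q\ge\|\psi\|_p$ for $\psi\ge0$ and $q<p<1$, provided the squared correlation is at most $(1-p)/(1-q)$. It applies with $p=1/R$ and $q=-1/R$.

Let $I_x$ and $O_x$ be the sets of directions $g$ for which $x$ is a head, respectively a tail, in $M(g)$. They have the same Gaussian measure $m_x$, since $O_x=-I_x$. Put $\bar m=\sum_xm_x\ge\delta n$, and ignore the points with $m_x=0$. Let $\psi_{t,x}(g)$ be the probability, given $g_t=g$, that a path through $M(g_1),\dots,M(g_t)$ ends at $x$. Then $\psi_{1,x}=1$ on $I_x$. By reversibility, $\psi_{t+1,y}(g)=P\psi_{t,x}(g)$ whenever $(x,y)\in M(g)$. Therefore the numbers
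\[
e_t=\sum_x\frac{m_x}{\bar m}\,\E[\log\psi_{t,x}\mid I_x]
\qquad\text{satisfy}\qquad
e_1=0,\quad e_{t+1}=\sum_x\frac{m_x}{\bar m}\,\E[\log P\psi_{t,x}\mid O_x].
\]
For $\psi=\psi_{t,x}$, restrict the integrals defining the two norms to $O_x$ and $I_x$, and apply Jensen's inequality. This gives
\[
\E[\log P\psi\mid O_x]+R\log\frac1{m_x}\ge\log\|P\psi\|_{-1/R}\ge\log\|\psi\|_{1/R}\ge\E[\log\psi\mid I_x]-R\log\frac1{m_x}.
\]
By concavity, $\sum_x\frac{m_x}{\bar m}\log\frac1{m_x}\le\log\frac n{\bar m}\le\log\frac1\delta$. Hence $e_{t+1}\ge e_t-2R\log\frac1\delta$. By Jensen's inequality again, the expected number of chains is $\sum_x\E\psi_{R,x}\ge\bar m\exp(e_R)\ge\delta^{2R^2}n$.
\end{proof}

Call a chain \emph{long} if $\|v_{x_R}-v_{x_0}\|>2r$. Long chains violate the triangle inequality for squared distances and will give feedback directly. The other chains show that $\Gamma$ carries large flows, which we can then find greedily.

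Call an edge $pp'$ of $\Gamma$ \emph{steep} for $g$ if $|\ip g{v_p-v_{p'}}|\ge\sigma R/8$. Scan the steep edges in a fixed order. Give each the largest amount that keeps the total at every center $p$ at most $\pi_p$. Let $h^g$ be the antisymmetric function that sends these amounts in the direction of increasing $\ip gv$, and put $|h^g|=\sum_e|h^g(e)|\le n$. It can be computed in $n^{1+o(1)}$ time, and $h^{-g}=-h^g$.

\begin{lemma}\label{lem:greedy}
If~\eqref{eq:large} holds and the expected number of long chains is less than $\kappa n$, then $\E|h^g|\ge\kappa n/2$ for $g\sim\calN(0,I_d)$.
\end{lemma}
\begin{proof}
Condition on $g_t$ and take $(x,y)\in M(g_t)$. By~\eqref{eq:pairs}, $\ip{g_R}{v_y-v_x}$ is Gaussian with mean at least $(1-1/R)^{R-1}\sigma\ge\sigma/e$ and variance at most $\Delta$. It is below $\sigma/4$ with probability $e^{-\Omega(1/\Delta)}$. Likewise, a fixed $x\in S'$ has $|\ip{g_R}{v_x-v_{\ctr(x)}}|>\sigma/16$ with probability $e^{-\Omega(1/r^2)}$. We have $1/r^2=(\log n)^{1/2-o(1)}$. So the expected number of chains with such a step or such an endpoint is $O(Rn)e^{-\Omega(1/r^2)}\le\kappa n$.

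By Lemma~\ref{lem:chains}, at least $2\kappa n$ chains in expectation have neither defect and are not long. For each of them, $\ctr(x_0)$ and $\ctr(x_R)$ are within distance $4r$, and their projections on $g_R$ differ by at least $\sigma R/4-\sigma/8\ge\sigma R/8$. They therefore form a steep edge for $g_R$. A center $p$ occurs at most $2\pi_p$ times as such an endpoint. Every steep edge has an endpoint that the greedy scan saturates, and the saturated centers have total $\pi$-value at most $2|h^{g_R}|$. So there are at most $4|h^{g_R}|$ of these chains.
\end{proof}

\subsection{A steered flow of low degree}

Suppose that $\E|h^g|\ge\kappa n/2$. Sample $\Phi$, put $z_p=\Phi v_p$, and let $h_e(u)=h^{\Phi^Tu}(e)$ for $u\in Q$. For each fixed $u$, the vector $\Phi^Tu$ is standard Gaussian. Hence $W=\E_u\sum_e|h_e(u)|$ has mean at least $\kappa n/2$ over $\Phi$, and $W\le n$. With probability at least $\kappa/5$ we therefore have
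\begin{equation}\label{eq:W}
W\ge\kappa n/4,\qquad\|\Phi\|\le3 .
\end{equation}

We identify a function $b$ on $Q$ with its multilinear polynomial $\sum_I\hat b(I)u^I$, and write $\|b\|_2^2=\E_ub(u)^2$. For $t\in[0,1]$, the value $b(tu)$ is the mean of $b(u')$, where $u'\in Q$ has independent coordinates and mean $tu$. If $u$ is uniform, so is $u'$. When $\hat b(\varnothing)=0$, define $\calA b:Q\to\RR^d$ by
\[
(\calA b)_i(u)=\sum_{I\ni i}\frac{\hat b(I)}{|I|}\,u^{I\setminus\{i\}}.
\]
This coordinate does not depend on $u_i$, and
\begin{equation}\label{eq:A}
\ip u{\calA b(u)}=b(u),\qquad\E_u(\calA b)_i=\hat b(\{i\}),\qquad\E_u\|\calA b\|^2=\sum_{I\ne\varnothing}\frac{\hat b(I)^2}{|I|}\le\|b\|_2^2 .
\end{equation}
So any family $f^u$ with zero mean becomes a steered flow when we apply $\calA$ to the net inflows and take $s_p=\|a_p\|$. We call this its \emph{canonical} steered flow. To bound the mass we use a variant of the level-one inequality~\cite[Section 5.4]{OD}.

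\begin{lemma}\label{lem:level}
Let $b:Q\to[-\pi,\pi]$ have mean zero, and let $\bar b(u)=b(u/2)$. For every $\lambda\ge1$,
\[
\E_u\|\calA\bar b(u)\|\le\lambda\,\E_u|b(u)|+2\pi e^{-\lambda^2/2}.
\]
\end{lemma}
\begin{proof}
Comparing coefficients gives $\calA\bar b(u)=\int_0^{1/2}(\nabla b)(tu)\,dt$. With $u'$ as above, multilinearity gives $(\nabla b)(tu)=\E[b(u')(u'-tu)]/(1-t^2)$. Let $Y$ be the inner product of $u'-tu$ with a fixed unit vector. Hoeffding's inequality gives $\Pr[|Y|>s]\le2e^{-s^2/2}$, so
\[
|\E[b(u')Y]|\le\lambda\E|b(u')|+\pi\E(|Y|-\lambda)_+\le\lambda\E|b(u')|+2\pi e^{-\lambda^2/2}.
\]
The right side thus bounds $(1-t^2)\|(\nabla b)(tu)\|$. Now average over $u$ and use $\int_0^{1/2}dt/(1-t^2)\le1$.
\end{proof}

\begin{lemma}\label{lem:learn}
Assume~\eqref{eq:W}. In $n^{1+o(1)}$ time one can construct w.h.p.\ a steered flow on $\Gamma$ with
\[
\gain\ge\frac{\sigma RW}{20},\qquad\frac{\sigma RW}{60}\le\Sigma\le C_0RW,\qquad\sum_e\ell(e)\le2W,\qquad\sum_{e\ni p}\ell(e)\le2\pi_p ,
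\]
where $C_0$ depends only on $\delta$. Its walk can be simulated in expected time $n^{o(1)}$.
\end{lemma}
\begin{proof}
\myparagraph{The exact smoothed flow}
The functions $h_e$ are odd, so they have mean zero. Let $b_p(u)$ be their net inflow at $p$. Then $|b_p|\le\pi_p$ and $\sum_p\E_u|b_p|\le2W$. Consider the canonical steered flow of $\bar h_e(u)=h_e(u/2)$. Averaging does not increase loads, so its total load is at most $W$, and the load at $p$ is at most $\pi_p$. We have $\ip u{z_p}=\ip{\Phi^Tu}{v_p}$, and $h$ sends flow up steep edges. By~\eqref{eq:A}, the gain is therefore
\[
\frac12\sum_p\E_u\bigl[b_p(u)\ip u{z_p}\bigr]\ge\frac12\cdot\frac{\sigma R}8\cdot W .
\]
Apply Lemma~\ref{lem:level} with $\lambda=\sqrt{2\log(4/\kappa)}=O(R)$. The mass is at most $2\lambda W+\kappa n/2=O(RW)$, with a constant depending only on $\delta$.

\myparagraph{Learning it}
We use the low-degree algorithm of Linial, Mansour and Nisan~\cite{LMN}. Put $\epsilon=1/(\Lambda\log n)$ and $j=\lceil\log_2(2/\epsilon)\rceil=o(\log n)$. Since $d=\Theta(\log n)$, the number of sets $I$ with $|I|\le j$ is $K\le(ed/j)^j=n^{o(1)}$.

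For an edge $e=pp'$ put $\pi_e=\min\{\pi_p,\pi_{p'}\}$, so that $|h_e|\le\pi_e$. The terms of $\bar h_e$ of degree above $j$ have total $2$-norm at most $2^{-j}\pi_e\le\epsilon\pi_e/2$. Run the greedy scan on $O(K\epsilon^{-2}\log n)$ uniform samples $u$. By Hoeffding's inequality, this estimates w.h.p.\ every coefficient of degree $1,\dots,j$ of every $\bar h_e$ to within $\epsilon\pi_e/(2\sqrt K)$. Let $f^u(e)$ be the polynomial with the estimated coefficients and no constant term. It is within $\epsilon\pi_e$ of $\bar h_e$ in $2$-norm. We return its canonical steered flow.

The errors on the edges at $p$ sum to at most $\Lambda\epsilon\pi_p=\pi_p/\log n$ in $2$-norm. This bounds the change in the load at $p$, and by~\eqref{eq:A} also the expected norm of the change in $a_p$. Since $\|z_p\|\le3$, the gain, mass and total load change by $O(n/\log n)=o(W)$. This proves the stated inequalities, with the lower bound on $\Sigma$ following from $\gain\le3\Sigma$.

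\myparagraph{Simulation}
All option weights at a state can be evaluated in time ${\rm poly}(\Lambda,K,d)=n^{o(1)}$. By Lemma~\ref{lem:walk}(b), the walk takes $O(d)$ steps in expectation. Each estimated coefficient on $e$ is at most $\pi_e$ in absolute value, so $s_p(u)\le\Lambda K\pi_p$. To sample the first state, choose $p$ in proportion to $\pi_p$ and $u$ uniformly, and accept with probability $s_p(u)/(\Lambda K\pi_p)$. The acceptance rate is at least $\Sigma/(\Lambda Kn)=n^{-o(1)}$.
\end{proof}

\subsection{Wrap-up: proof of the second oracle bound}\label{sec:elwrap}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}(b)]
Any weighted family of sequences $(y_0,\dots,y_s)$ in $S$ defines two graphs: $D$ consists of the pairs $y_0y_s$, and $F$ of the consecutive pairs. Then $D(Z)\le F(Z)$ for every $Z$, so such an output is always sound. After computing the clustering of Lemma~\ref{lem:scale}, the oracle runs two stages.

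\myparagraph{Stage 1}
Sample $O(\kappa^{-1}\log n)$ independent sequences $g_1,\dots,g_R$ and compute their chains. This takes $\log^{1+o(1)}n$ maximum flows, and no others are needed. Suppose that some sequence has at least $\kappa n/2$ long chains. Give each of them weight $\alpha/(\kappa nR\Delta)$. A long chain has squared end-to-end distance above $4R\Delta$, and its squared steps sum to at most $R\Delta$. Hence $\calE(D)-2\calE(F)\ge\alpha$. The degrees are at most $2\alpha/(\kappa n\Delta)\le(\alpha\log n)/n$, and we return $(D,F)$.

If~\eqref{eq:large} fails, then w.h.p.\ some call to ${\tt Matching}$ terminates the oracle. If the expected number of long chains is at least $\kappa n$, then each sequence succeeds with probability at least $\kappa/2$, so Stage~1 succeeds w.h.p. In the remaining case, Lemma~\ref{lem:greedy} gives $\E|h^g|\ge\kappa n/2$. We show that Stage~2 then succeeds.

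\myparagraph{Stage 2}
In one trial we sample $\Phi$, construct the steered flow of Lemma~\ref{lem:learn}, and run $q=n\lceil\log^2n\rceil$ independent walks. Suppose that~\eqref{eq:W} and the conclusion of that lemma hold. By Lemma~\ref{lem:walk}, the endpoints of a walk and its number $s$ of moves satisfy
\[
\E\|v_{X'}-v_X\|\ge\frac{\gain}{9\Sigma}\ge\gamma:=\frac\sigma{180C_0},\qquad\E s\le\frac{120\sqrt d}{\sigma R}.
\]
The constant $\gamma$ does not depend on $\theta$. Call a walk \emph{useful} if $\|v_{X'}-v_X\|\ge\gamma/2$ and $s\le960\sqrt d/(\gamma\sigma R)$. Distances are at most $2$, so the first condition has probability at least $\gamma/4$. The second fails with probability at most $\gamma/8$. W.h.p.\ at least $\gamma q/16$ walks are useful.

Let a useful walk visit the centers $p_0,\dots,p_s$, and replace each $p_i$ by an independent uniform point $y_i\in\ctr^{-1}(p_i)$. Consecutive points are within distance $6r$. Since $r=o(1)$ and $r^2=R\theta/\sqrt d$,
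\[
\|v_{y_s}-v_{y_0}\|^2\ge\frac{\gamma^2}9,\qquad
\sum_{i=1}^s\|v_{y_i}-v_{y_{i-1}}\|^2\le36sr^2\le\frac{34560\,\theta}{\gamma\sigma}.
\]
Fix $\theta$ so that the last quantity is at most $\gamma^2/36$. Giving each sequence weight $288\alpha/(\gamma^3q)$ yields $\calE(D)-2\calE(F)\ge\alpha$, with $\Ot(n)$ edges.

It remains to bound the degrees. A useful walk has $s\ge1$, so a center $p$ occurs among $p_0,\dots,p_s$ at most as often as the walk moves along an edge at $p$. That number has expectation at most $2\sqrt d\,\pi_p/\Sigma$. A fixed point of $\ctr^{-1}(p)$ thus occurs at most $2\sqrt d/\Sigma=O(\sqrt d/(\kappa n))$ times per walk in expectation. Each walk contributes $O(\sqrt d)$ occurrences. By a Chernoff bound, w.h.p.\ every point occurs $O(q\sqrt d/(\kappa n))$ times in total. The degrees are then $O(\alpha\sqrt d/(\kappa n))\le(\alpha\log n)/n$.

We cut off each trial after $n^{1+o(1)}$ time and check its output against (ii). By Markov's inequality for the running time, a trial succeeds with probability $\Omega(\kappa)$. So one of $O(\kappa^{-1}\log n)$ independent trials succeeds w.h.p., and Stage~2 takes $n^{1+o(1)}$ time in all.
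\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACMM} A.~Agarwal, M.~Charikar, K.~Makarychev, and Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for min UnCut, min 2CNF deletion, and directed cut problems. In \emph{STOC}, 2005.

\bibitem{AHK} S.~Arora, E.~Hazan, and S.~Kale. $O(\sqrt{\log n})$ approximation to sparsest cut in $\tilde O(n^2)$ time. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{AK} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{J. ACM}, 63(2), 2016.

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 56(2), 2009.

\bibitem{BFR} J.~Bierkens, P.~Fearnhead, and G.~Roberts. The zig-zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Ann. Statist.}, 47(3), 2019.

\bibitem{Borell} C.~Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.}, 180, 1982.

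\bibitem{CKR} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. In \emph{SODA}, 2001.

\bibitem{CKL} L.~Chen, R.~Kyng, Y.~Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{J. ACM}, 72(3), 2025.

\bibitem{Cohen} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.}, 55(3), 1997.

\bibitem{DIIM} M.~Datar, N.~Immorlica, P.~Indyk, and V.~Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{KRV} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 56(4), 2009.

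\bibitem{Kol} V.~Kolmogorov. A simpler and parallelizable $O(\sqrt{\log n})$-approximation algorithm for sparsest cut. \emph{ACM Trans. Algorithms}, 21(4), 2025.

\bibitem{KS} V.~Kolmogorov and J.~Spalding-Jamieson. Fast approximation algorithms for balanced edge and vertex separators. arXiv:2603.15782, 2026.

\bibitem{LTW} L.~C. Lau, K.~C. Tung, and R.~Wang. Fast algorithms for directed graph partitioning using flows and reweighted eigenvalues. In \emph{SODA}, 2024.

\bibitem{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46(6), 1999.

\bibitem{LMN} N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits, Fourier transform, and learnability. \emph{J. ACM}, 40(3), 1993.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OAI} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, \texttt{github.com/openai/math}, September 2026.

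\bibitem{OSVV} L.~Orecchia, L.~Schulman, U.~Vazirani, and N.~Vishnoi. On partitioning graphs via single commodity flows. In \emph{STOC}, 2008.

\bibitem{Peng} R.~Peng. Approximate undirected maximum flows in $O(m\polylog(n))$ time. In \emph{SODA}, 2016. arXiv:1411.7631.

\bibitem{Sherman} J.~Sherman. Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut. In \emph{FOCS}, 2009. arXiv:0908.1379.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\bibitem{SJ} J.~Spalding-Jamieson. Optimal average distortion for non-expansive embeddings of Euclidean metrics into the line: With applications to cut-matching games and vertex expansion. arXiv:2610.41945, 2026.

\end{thebibliography}

\end{document}
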